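\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\He}{\mathcal{H}}
\newcommand{\Hea}{\mathcal{H}_{\mathrm{aff}}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
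\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cores}

\begin{document}

\title[Hecke modules and weights in admissible representations]{Simple pro-$p$ Iwahori-Hecke modules and weights in irreducible admissible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split connected reductive group over a finite extension $F$ of $\Qp$. Assume that $[F:\Qp]$ exceeds an explicit bound depending only on the root system. We show that every simple module over the mod $p$ pro-$p$ Iwahori-Hecke algebra is a composition factor of the invariants of an irreducible admissible representation of $G$. We also show that every weight occurs in an irreducible admissible supersingular representation. In particular all universal supersingular representations are non-zero, which answers a question of Abe, Henniart, Herzig and Vign\'eras for these fields. There is no condition on $p$ or on the type of $G$. The representations are found in the quotient of a space of automorphic forms by the parabolic inductions of its ordinary parts.
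\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Let $F$ be a finite extension of $\Qp$, let $G$ be the group of $F$-points of a split connected reductive group, and let $k$ be an algebraically closed field of characteristic $p$. Fix a hyperspecial subgroup $K$ and a pro-$p$ Iwahori subgroup $I\subseteq K$. For a non-zero admissible $k$-representation $\pi$ of $G$, the space $\pi^I$ is a non-zero finite dimensional module over $\He=k[I\backslash G/I]$.

The simple $\He$-modules are completely known \cite{Oll14,Vig17,Abe19}. The irreducible admissible representations are known only in terms of the supersingular representations of Levi subgroups \cite{AHHV}, and these are poorly understood beyond $\mathrm{GL}_2(\Qp)$ and a few related groups. The problem of relating the two lists is what motivates Dupr\'e's study of simple $\He$-modules up to homotopy \cite{Dup}. Any such comparison raises a prior question: does every simple $\He$-module appear in the invariants of some irreducible admissible representation?

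There is a parallel question for $K$. Let $V$ be a \emph{weight}, i.e.\ an irreducible smooth representation of $K$, and let $\psi$ be a supersingular character of the commutative algebra $\End_G(\ind_K^GV)$. The \emph{universal supersingular representation} is
\[
\pi(V,\psi)=\ind_K^GV\otimes_{\End_G(\ind_K^GV),\psi}k .
\]
Every supersingular representation is a quotient of one of these. Abe, Henniart, Herzig and Vign\'eras ask whether $\pi(V,\psi)$ is always non-zero \cite[Question 12]{AHHVq}.

For $\mathrm{GL}_2(F)$, Pa\v{s}k\=unas \cite{Pas04} constructs admissible supersingular representations by gluing injective envelopes along the tree, a method tied to rank one. Herzig, Kozio\l{} and Vign\'eras \cite{HKV} prove that every $G$ has at least one supersingular representation, but their construction does not reach a prescribed weight or Hecke module. Grosse-Kl\"onne \cite{GK14} gives a criterion for $\ind_K^GV$ to be free over its endomorphism ring, and verifies it in cases with $F=\Qp$. For $\mathrm{GL}_n$ over unramified fields, Feng, Lee, Li, McDonald and Reddy \cite{FLLMR} map $\pi(V,\psi)$ non-trivially to spaces of automorphic forms for a range of generic weights. They use Galois representations and results on the Serre weight conjectures.

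We answer both questions for all split groups and all $p$, provided that $F$ has large enough degree.

\subsection{Main results}
Let $e$ and $f$ be the ramification index and the residue degree of $F$. Let $d$ be the largest rank and $h$ the largest Coxeter number of an irreducible component of the root system. Our hypothesis is
\begin{equation}\tag{$*$}\label{star}
e\geq 2h\qquad\text{or}\qquad f\geq d\,(3\log_2h+4).
\end{equation}
It holds as soon as $[F:\Qp]\geq 2hd(3\log_2h+4)$. For a given root system and a given $p$ it therefore excludes only finitely many fields.

\begin{thmx}\label{thmA}
Assume \eqref{star}. For every weight $V$ and every supersingular character $\psi$, the representation $\pi(V,\psi)$ has an irreducible admissible supersingular quotient. In particular $\pi(V,\psi)\neq0$.
\end{thmx}

\begin{thmx}\label{thmB}
Assume \eqref{star}. Every simple $\He$-module $\m$ is a composition factor of $\pi^I$ for some irreducible admissible representation $\pi$ of $G$. If $\m$ is supersingular, then so is $\pi$.
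\end{thmx}

We make no claim for the fields excluded by \eqref{star}, which include $\Qp$, and we have not tried to optimise the bound. Theorem \ref{thmB} does not assert that $\m$ is a \emph{submodule} of $\pi^I$, so it does not settle \cite[Question 13]{AHHVq}.

A natural source of admissible representations is $\Pi=C^\infty(\Gamma\backslash G,k)$ for a torsion-free cocompact lattice $\Gamma$. Finding a supersingular eigenvector of given weight in $\Pi$ means forcing Hecke eigenvalues to vanish, and for a general group we know no way to do so. We look instead in a quotient of $\Pi$. Write $R_P$ for the right adjoint of $\Ind_P^G$, which is Emerton's functor of ordinary parts.

\begin{thmx}\label{thmC}
Suppose that $G$ is almost simple and simply connected of rank $d$, and that $[F:\Qp]\geq d+2$. Let $Q_0$ be the quotient of $\Pi$ by the images of $\Ind_P^GR_P\Pi$ for all proper standard parabolic subgroups $P$, and let $Q=Q_0/Q_0^G$. Then the $\He$-module $Q^I$ is supersingular.
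\end{thmx}

It remains to show that $Q$ is large. The representations $\Ind_P^GR_P\Pi$ form a complex which resolves $Q$ up to trivial representations. This gives a class in $\Ext^d_G(Q,Y)$, where $Y$ is induced from the Borel subgroup. Because $\Pi$ is injective over $K$, suitable products of $d$ degree one classes in $\Ext^d_K(V,Y)$ come from maps $V\to Q$. So Theorems \ref{thmA} and \ref{thmB} reduce to two statements. One is the existence of \emph{ordinary} automorphic forms with any given tame character, which we prove by a $p$-adic trace argument. The other is the non-vanishing of certain cup products in the cohomology of a unipotent group, and this is where \eqref{star} is used.

Several ingredients have precedents. The complex is modelled on the one defining the Aubert involution \cite{Aub95}, and our cup products imitate Kostant's classes \cite{Kos61}. Breuil and Herzig \cite{BH15} used the injectivity of ordinary parts to find extensions of principal series in completed cohomology. In rank one, our mechanism is the appearance of supersingular modules in the first cohomology of a principal series, cf.\ \cite{BP12,Koz19}.

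\subsection{Organisation of the paper}
In \S2 we recall what we need about Hecke modules and ordinary parts. In \S3 we construct ordinary automorphic forms. In \S4 we prove Theorem \ref{thmC} and relate $Q$ to cup products, whose non-vanishing is shown in \S5. Theorems \ref{thmA} and \ref{thmB} are proved in \S6.

\subsection{Notation and conventions}
Let $\Oo$, $\varpi$ and $\Fq$ be the ring of integers, a uniformiser and the residue field of $F$. Put $n=[F:\Qp]=ef$ and fix an embedding $\Fq\subseteq k$. We fix a Chevalley model with $K$ as its group of $\Oo$-points, a Borel subgroup $B=TU$, and root homomorphisms $x_\alpha:F\to U_\alpha$. We write $\Phi\supseteq\Phi^+$ for the roots and the positive roots, and $W_0$ for the Weyl group. For a closed subgroup $L\subseteq G$ we put $L_0=L\cap K$. The group $I$ is the preimage of $U(\Fq)$ in $K$, and $T_1=T\cap I$. We view $T(\Fq)=T_0/T_1$ inside $T_0$ by Teichm\"uller lifts. A bar denotes the opposite unipotent radical.

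Representations are smooth and $k$-linear, and $\Ext$ groups and derived categories are formed with smooth representations. We write $C^\infty(X)$ for the locally constant functions $X\to k$. Hecke modules are right modules.

From \S3 to \S6.2 we assume that $G$ is almost simple and simply connected, with simple roots $\alpha_1,\dots,\alpha_d$. Then $G$ is perfect and $d<h$.

\section{Reminders on Hecke modules and ordinary parts}

\subsection{Simple modules and supersingularity}
We follow the notation of \cite[\S2, \S5.1]{Dup}. Let $S$ be the set of simple affine reflections. For $s\in S$, let $\alpha_s\in\Phi$ be the gradient of the corresponding simple affine root, and let $\hat s$ be the usual lift of $s$. The subalgebra $\Hea\subseteq\He$ is generated by the $T_t$ for $t\in T(\Fq)$ and the $T_{\hat s}$. It equals $\He$ when $G$ is semisimple and simply connected.

For a character $\xi$ of $T(\Fq)$ put $S_\xi=\{s\in S\mid \xi\circ\alpha_s^\vee=1\}$. The characters of $\Hea$ are the $\chi=(J,\xi)$ with $J\subseteq S_\xi$, where $\chi(T_t)=\xi(t)$, and $\chi(T_{\hat s})$ is $-1$ for $s\in J$ and $0$ otherwise. Such a character is \emph{supersingular} if no irreducible component $S'$ of $S$ satisfies both $S'\subseteq S_\xi$ and $J\cap S'\in\{\emptyset,S'\}$.

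A simple $\He$-module is supersingular if and only if it contains a supersingular character $\chi$. The simple modules containing $\chi$ are the $(\chi\otimes\rho)\otimes_{\He_\chi}\He$, where $\rho$ is an irreducible representation of the stabiliser $\widetilde\Omega_\chi$ on which $T(\Fq)$ acts by $\xi$ \cite[Theorem 6.18]{Vig17}. Here $\widetilde\Omega$ is the group of length zero elements, and $\Omega=\widetilde\Omega/T(\Fq)$ is an abelian quotient of $G$. Supersingularity is detected by the centre of $\He$. Hence a finite dimensional module is the direct sum of a supersingular module and a module without supersingular composition factors.

In general the simple modules are the $I_\He(P,\mathfrak n,P')$. Here $P=MN\subseteq P'\subseteq P(\mathfrak n)$ are standard parabolic subgroups and $\mathfrak n$ is a simple supersingular $\He_M$-module \cite{Abe19}. This module is a subquotient of $\Ind_{\He_M}^\He\mathfrak n$. It is not killed by the right adjoint of parabolic induction from the Levi subgroup of $P'$, cf.\ \cite[Theorem 5.20]{Abe19b} and \cite[\S3.3]{Dup}.

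\begin{thm}[\cite{AHHV,OV18}]\label{OV}
\begin{enumerate}
\item For an irreducible admissible representation $\pi$, the following are equivalent: $\pi$ is supersingular; $\pi^I$ is supersingular; $\pi^I$ has a supersingular subquotient; $\pi$ is not a subquotient of $\Ind_P^G\sigma$ with $P\neq G$ and $\sigma$ irreducible admissible.
\item Taking pro-$p$ Iwahori invariants commutes with parabolic induction and with its right adjoint.
\end{enumerate}
\end{thm}

Since $F$ has characteristic zero, $k[[K]]$ is noetherian. So admissible representations are artinian, and their subquotients are admissible.

\begin{lem}\label{devissage}
\begin{enumerate}
\item If $P\neq G$ and $\tau$ is admissible, then $\Ind_P^G\tau$ has no irreducible supersingular subquotient.
\item If $X$ is admissible and $\m$ is a composition factor of $X^I$, then $\m$ is a composition factor of $\pi^I$ for some irreducible subquotient $\pi$ of $X$.
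\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\pi$ be an irreducible subquotient, and choose $\tau_1\subseteq\tau$ minimal such that $\pi$ is a subquotient of $\Ind_P^G\tau_1$. The values of any one function in $\Ind_P^G\tau_1$ generate a finitely generated representation. So $\tau_1$ is finitely generated and has a maximal proper subrepresentation $\tau_2$. By minimality $\pi$ is a subquotient of $\Ind_P^G(\tau_1/\tau_2)$, and Theorem \ref{OV} applies.

(2) Choose $X_1\subseteq X$ minimal such that $\m$ occurs in $X_1^I$. Then $X_1$ is generated by $X_1^I$, so it has a maximal proper subrepresentation $X_2$. By left exactness $\m$ occurs in $(X_1/X_2)^I$.
\end{proof}

\begin{lem}\label{criterion}
Let $G$ be almost simple and simply connected. Let $X$ be admissible, with $X^G=0$ and $R_PX=0$ for all maximal proper standard $P$. Then $X^I$ is supersingular.
\end{lem}

\begin{proof}
Otherwise $X^I$ has a simple submodule $\m=I_\He(P,\mathfrak n,P')$ with $P\neq G$. By transitivity $R_{P'}X=0$ if $P'\neq G$, so Theorem \ref{OV}(2) forces $P'=G$. Then the simple roots of $P$ are orthogonal to all the others. As $\Phi$ is irreducible, $P=B$ and $\m$ is the trivial character. A vector $v\in\m$ is fixed by $T_0$ and equals $v(1+T_{\hat s})$, which is fixed by the parahoric subgroup attached to $s$. These subgroups generate $G$, contradicting $X^G=0$.
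\end{proof}

\subsection{Ordinary parts}
Let $P=MN$ and $P'=M'N'$ be standard. The functor $\Ind_P^G$ is fully faithful, its right adjoint $R_P$ preserves admissibility, and
\begin{equation}\label{RInd}
R_{P'}\Ind_P^G\cong\Ind_{P\cap M'}^{M'}R_{P'\cap M},
\end{equation}
cf.\ \cite[\S1.2]{AHV19}. Choose $z$ central in $M$ which strictly contracts a compact open subgroup $N^\circ\subseteq\overline N_0$. It acts on $H^m(N^\circ,X)$ by the Hecke action, and we put
\[
R_P^mX=H^m(N^\circ,X)[z^{-1}].
\]
These are the derived functors of $R^0_P$ on smooth representations. On admissible representations they agree with Emerton's $H^m\mathrm{Ord}_{\overline P}$, and $R^0_P=R_P$ \cite{Em1,Em2,AHV19}.

If $X$ is admissible and injective over $K$, then $R_PX$ is injective over $M_0$. Indeed, $z$ acts locally finitely on the injective $M_0$-representation $X^{\overline N_0}$, so $R_PX$ is a direct summand of it (cf.\ \cite[\S4.3]{BH15}).

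The results of \cite{Em2,Hau18} are stated for finite coefficient fields. We only apply them to representations defined over $\Fp$, and all functors involved commute with extension of scalars.

\begin{lem}\label{vanishing}
Let $P'\neq G$.
\begin{enumerate}
\item If $\tau$ is admissible and injective over $M_0$, then $R^m_{P'}(\Ind_P^G\tau)=0$ for $0<m<n$.
\item We have $R^m_{P'}(\one)=0$ for $m<n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Hauseux \cite[\S3.3]{Hau18}, $R^m_{P'}(\Ind_P^G\tau)$ has a filtration indexed by the minimal representatives $w$ of the double cosets of the Weyl groups of $M$ and $M'$. The piece indexed by $w$ is zero whenever $R^{m-n\ell(w)}_{P_w}\tau=0$, where $P_w$ is a certain standard parabolic subgroup of $M$. For $w\neq1$ the degree $m-n\ell(w)$ is negative. For $w=1$ it is positive, and $\tau$ is injective.

(2) Let $D\geq n$ be the dimension of $\overline{N'}$ over $\Qp$. The Hecke action of $z$ on $H^m(N^\circ,k)$ is a corestriction. By Poincar\'e duality it is, up to a unit, adjoint to the endomorphism of $H^{D-m}(N^\circ,k)$ induced by conjugation by $z$. The latter is nilpotent for $D-m>0$, since $z$ is contracting.
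\end{proof}

\section{Ordinary automorphic forms}

Recall that $G$ is now almost simple and simply connected.

\begin{prop}\label{ordinary}
There are an element $t\in T$, with $|\alpha(t)|>1$ for all $\alpha\in\Phi^+$, and a torsion-free cocompact lattice $\Gamma\subseteq G$ with the following property. For every character $\xi$ of $T(\Fq)$, the representation $R_BC^\infty(\Gamma\backslash G)$ contains a non-zero vector on which $T_0$ acts by $\xi$ and $t$ acts by a scalar different from $1$.
\end{prop}

\subsection{Lattices and traces}
Choose a totally real field $E$ with a single place $v$ above $p$ and with $E_v=F$. By \cite[Theorem B]{BH78} there is a group $\mathbf G$ over $E$ which is compact at all real places and has $\mathbf G(E_v)=G$. Choose a compact open subgroup $K^v=\prod_{w\neq v}K_w$ of the finite adelic points away from $v$. We require one factor $K_{w_0}$ to be a torsion-free pro-$\ell$ group, with $\ell\neq p$. Then $\Lambda=\mathbf G(E)\cap K^v$ is a torsion-free cocompact lattice in $G$. We let $\Gamma$ run over the groups $\Lambda\cap K'$ with $K'$ open and normal in $K^v$, and we put $\widehat\Lambda=\varprojlim\Lambda/\Gamma\subseteq K^v$.

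Let $t$ satisfy the stated inequalities, and put $I'=T_0I$ and $\overline U_I=\overline U\cap I$. The operator $h_t=\sum_{u\in\overline U_I/t\overline U_It^{-1}}ut$ acts on $I$-invariants, and $h_t^m=h_{t^m}$. An eigenvector of $h_t$ in $C^\infty(\Gamma\backslash G)^I$ with non-zero eigenvalue gives an eigenvector of $t$ in $R_BC^\infty(\Gamma\backslash G)$ with the same eigenvalue and the same action of $T_0$.

The element $t$ acts on $\Lambda\backslash G/T_0$ on the right. Let $\Fix(m)$ be the set of fixed points of $t^m$. For $y=\Lambda gT_0\in\Fix(m)$ there are unique $\gamma_{y,m}\in\Lambda$ and $u_{y,m}\in T_0$ with
\[
g^{-1}\gamma_{y,m}\,g=t^mu_{y,m}.
\]
The conjugacy class of $\gamma_{y,m}$ and the element $u_{y,m}$ depend only on the $t$-orbit of $y$.

Every element of $I't^mI'$ is $I'$-conjugate to an element of $t^mT_0$, by successive approximation in the Iwahori decomposition (cf.\ \cite{Cas77}). The conjugating element is unique modulo $T_0$. Thus $\Fix(m)$ is in bijection with the set of $\Lambda$-orbits of pairs $(gI',\gamma)$ with $g^{-1}\gamma g\in I't^mI'$. As $\Lambda\backslash G/I'$ is finite, $\Fix(m)$ is finite, and it is non-empty for some $m$. Replacing $t$ by a power, we may fix $y_0\in\Fix(1)$. Put $\gamma=\gamma_{y_0,1}$ and $u_0=u_{y_0,1}$.

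Fix $\xi$ and let $\tilde\xi$ be its Teichm\"uller lift. Let $\mathcal A_\Gamma$ be the module of functions from $\Gamma\backslash G/I$ to the Witt vectors $W(k)$ on which $T_0$ acts by $\tilde\xi$. A class function $\theta$ on $\Lambda/\Gamma$ acts on $\mathcal A_\Gamma[1/p]$ by $\phi\mapsto|\Lambda/\Gamma|^{-1}\sum_\delta\theta(\delta)\phi(\delta^{-1}\,\cdot)$. Summing diagonal entries gives
\begin{equation}\label{trace}
S(m,\theta):=\operatorname{tr}(\theta\circ h_t^m)=\sum_{y\in\Fix(m)}\theta(\gamma_{y,m})\,\tilde\xi(u_{y,m})^{-1}.
\end{equation}

\subsection{Separating a closed orbit}
An element of a profinite group is uniquely a commuting product of a $p$-part and a prime-to-$p$ part. In a finite group, and for $a$ large, the $p^a$-th powers of two elements are conjugate if and only if their prime-to-$p$ parts are.

\begin{lem}\label{roots}
Let $y\in\Fix(m)$ and $m'\geq1$. Suppose that the prime-to-$p$ parts of $\delta=\gamma_{y,m}$ and $\gamma^{m'}$ are conjugate in $\widehat\Lambda$. Then $m=m'$, $y\in\Fix(1)$ and $u_{y,1}=u_0$.
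\end{lem}

\begin{proof}
Since $K_{w_0}$ is pro-$\ell$, the elements $\delta$ and $\gamma^{m'}$ are conjugate in $K_{w_0}$, and hence over $\overline E$. So $t^mu_{y,m}$ and $(tu_0)^{m'}$ are $W_0$-conjugate. All positive roots have absolute value greater than $1$ on both, so they are equal. Thus $m=m'$ and $u_{y,m}=u_0^m$.

All positive powers of $\gamma$ have the same centraliser, a maximal torus. Suppose that $a$ is a point of $\mathbf G$ over an extension of $E$ with $a\gamma^{mr}a^{-1}=\delta^r$ for some $r\geq1$. Then $\delta_0=a\gamma a^{-1}$ is independent of $a$ and $r$, so it lies in $\mathbf G(E)$. Computing at $v$ gives $\delta_0=g\,tu_0\,g^{-1}$, where $y=\Lambda gT_0$.

Let $w\neq v$ be a finite place. It does not divide $p$, so $p$-parts in $K_w$ have finite order. By hypothesis we may therefore take $a\in K_w$ and $r$ a large power of $p$. Hence $\delta_0\in K_w$ for all such $w$. So $\delta_0\in\Lambda$, which proves the lemma.
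\end{proof}

\begin{proof}[Proof of Proposition \ref{ordinary}]
There are finitely many $\xi$, and we may intersect lattices. So it suffices to show, for fixed $\xi$, that $h_t$ has an eigenvalue other than $0$ and $1$ on some $\mathcal A_\Gamma/p$. Suppose not. Then $h_t^{p^a}$ converges to an idempotent on each $\mathcal A_\Gamma$. For fixed $\Gamma$ and $\theta$ this gives
\begin{equation}\label{limit}
S(p^a,\theta)-S((p+1)p^a,\theta)\longrightarrow0\qquad(a\to\infty).
\end{equation}

Let $N\geq1$ be the number of $y\in\Fix(1)$ such that the prime-to-$p$ parts of $\gamma_{y,1}$ and $\gamma$ are conjugate in $\widehat\Lambda$. Choose $b$ with $p^b\nmid N$. Next choose $\Gamma$ so small that the following holds for $c\in\{1,p+1\}$ and all $y\in\Fix(cp^b)$: the prime-to-$p$ parts of $\gamma_{y,cp^b}$ and $\gamma^{p^b}$ are conjugate in $\Lambda/\Gamma$ only if they are conjugate in $\widehat\Lambda$. This is a finite set of conditions.

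Let $\theta_a$ be the characteristic function of the class of $\gamma^{p^a}$ in $\Lambda/\Gamma$, and consider \eqref{trace} for $S(cp^a,\theta_a)$ with $a$ large. The points outside $\Fix(cp^b)$ lie in $t$-orbits of size divisible by $p^b$, so they contribute $0$ modulo $p^b$. For $y\in\Fix(cp^b)$ we have $\gamma_{y,cp^a}=\gamma_{y,cp^b}^{\,p^{a-b}}$. By the choice of $\Gamma$ and Lemma \ref{roots}, such a point contributes only if $c=1$ and it is one of the $N$ points above. Hence
\[
S(p^a,\theta_a)\equiv N\,\tilde\xi(u_0)^{-p^a},\qquad S((p+1)p^a,\theta_a)\equiv0\pmod{p^b}.
\]
The $\theta_a$ run through a finite set, so this contradicts \eqref{limit}.
\end{proof}

\section{The complex of ordinary parts}

In this section we assume $n\geq d+2$, which follows from \eqref{star}.

\subsection{A supersingular quotient}
Let $\Gamma$ be a torsion-free cocompact lattice and $\Pi=C^\infty(\Gamma\backslash G)$. Over $K$ this is a finite sum of copies of $C^\infty(K)$, so it is admissible and injective. For $\Theta\subseteq\{1,\dots,d\}$ let $P_\Theta=M_\Theta N_\Theta$ be the standard parabolic subgroup with simple roots $\{\alpha_i\}_{i\in\Theta}$. Put
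\[
\tau_\Theta=R_{P_\Theta}\Pi,\qquad A_\Theta=\Ind_{P_\Theta}^G\tau_\Theta .
\]
Each $\tau_\Theta$ is admissible and injective over $M_{\Theta,0}$.

The counit $A_\Theta\to\Pi$ is universal among maps to $\Pi$ from representations induced from $P_\Theta$. So for $\Theta'\subseteq\Theta$ there is a unique map $A_{\Theta'}\to A_\Theta$ over $\Pi$. It is induced from a map $\Ind_{P_{\Theta'}\cap M_\Theta}^{M_\Theta}\tau_{\Theta'}\to\tau_\Theta$, by full faithfulness. These maps form a commutative cube. Let $C$ be its total complex, with $A_\Theta$ in degree $|\Theta|-d$:
\[
C:\quad A_\emptyset\longrightarrow\bigoplus_{|\Theta|=1}A_\Theta\longrightarrow\cdots\longrightarrow\bigoplus_{|\Theta|=d-1}A_\Theta\longrightarrow\Pi .
\]
Then $H^0(C)=Q_0$, and $Q=Q_0/Q_0^G$. The next result contains Theorem \ref{thmC}.

\begin{thm}\label{resolution}
The group $G$ acts trivially on $H^b(C)$ for $b<0$, and $Q^I$ is supersingular.
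\end{thm}

\begin{proof}
Let $P$ be the maximal parabolic subgroup omitting $\alpha_i$, and let $\Theta\ni i$. By \eqref{RInd}, the representation $\Ind_P^GR_PA_\Theta$ is induced from $P_{\Theta\setminus\{i\}}$. It therefore has the same universal property as $A_{\Theta\setminus\{i\}}$. So $A_{\Theta\setminus\{i\}}\to A_\Theta$ is the counit for $P$, and $R_P$ turns it into an isomorphism. Thus the complex $R_P(C)$ is acyclic.

Let $\mathbb H^\bullet$ be the hypercohomology of $C$ for the functor $R^0_P$. In the spectral sequence $R^m_P(C^a)\Rightarrow\mathbb H^{a+m}$ the row $m=0$ is exact. The rows $0<m<n$ vanish by Lemma \ref{vanishing}(1). Since $a\geq-d$, we get $\mathbb H^b=0$ for $b\leq0$.

Now let $b\leq0$, and assume by induction that $G$ acts trivially on $H^{b'}(C)$ for all $b'<b$. Consider the spectral sequence $R^m_P(H^a(C))\Rightarrow\mathbb H^{a+m}$. The differentials leaving $R^0_P(H^b(C))$ land in subquotients of $R^r_P(H^{b-r+1}(C))$ with $2\leq r\leq d+1<n$. These vanish by Lemma \ref{vanishing}(2). Hence $R_P(H^b(C))=0$.

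Put $X=H^b(C)/H^b(C)^G$. Since $R^1_P(\one)=0$, we have $R_PX=0$ for every maximal $P$. Since $G$ is perfect, $X^G=0$. So $X^I$ is supersingular by Lemma \ref{criterion}. For $b=0$ this is the second assertion. For $b<0$, an irreducible subrepresentation of $X$ would be supersingular, and also a subquotient of some $A_\Theta$ with $P_\Theta\neq G$. This is excluded by Lemma \ref{devissage}(1). So $X=0$, which completes the induction.
\end{proof}

\subsection{The connecting class}
From now on we take $t$ and $\Gamma$ as in Proposition \ref{ordinary}. The representation $\tau_\emptyset$ of $T$ is locally finite. Let $\tau$ be its direct summand on which $t-1$ is invertible, and put $Y=\Ind_B^G\tau$. Then $\tau$ is injective over $T_0$ and contains every character of $T(\Fq)$. So we may fix a split $T_0$-equivariant injection
\[
\varphi_\emptyset:C^\infty(T_0)\hookrightarrow\tau .
\]

\begin{lem}\label{orthogonal}
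We have $\Ext^m_G(\one,Y)=0$ for all $m$.
\end{lem}

\begin{proof}
By Shapiro's lemma these groups are $H^m(B,\tau)$. It suffices to show that the open normal subgroup $B'=\langle t\rangle T_0U$ has no cohomology in $\tau$. The group $B'$ is the ascending HNN extension of $B_0$ along $b\mapsto t^{-1}bt$. So its cohomology vanishes if $1-t^*$ is bijective on $H^\bullet(B_0,\tau)$, where $t^*$ is the induced endomorphism.

We check this on the Hochschild--Serre terms $H^a(T_0,H^b(U_0,k)\otimes\tau)$. For $b>0$ the operator $t^*$ is nilpotent, because $t^{-1}$ contracts $U_0$. For $b=0$ it is given by the action of $t$ on $\tau$, and $t-1$ is invertible there.
\end{proof}

The cone of $C\to Q$ has trivial cohomology representations, by Theorem \ref{resolution}. Hence the projection $C\to A_\emptyset[d]\to Y[d]$ factors uniquely, in the derived category of $G$, through a class
\[
\varepsilon\in\Ext^d_G(Q,Y).
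\]

Let $E_i=C^\infty(U_{\alpha_i,0})$, with $k\subseteq E_i$ the constants. It is a representation of $U_0$ through the homomorphism $U_0\to U_{\alpha_i,0}$ given by the $\alpha_i$-coordinate. Put $L=\bigotimes_{i=1}^d(E_i/k)$. The product of the $d$ extensions $0\to k\to E_i\to E_i/k\to0$ is a class in $\Ext^d_{U_0}(L,k)$. For a representation $V$ of $K$, pulling back this class gives a map
\[
\partial_V:\Hom_{U_0}(V,L)\longrightarrow\Ext^d_{U_0}(V,k).
\]
On the other hand $\varphi_\emptyset$ induces a split injection $\Ind_{U_0}^Kk\to Y$ over $K$, and hence an injection
\[
\iota_V:\Ext^d_{U_0}(V,k)=\Ext^d_K(V,\Ind_{U_0}^Kk)\hookrightarrow\Ext^d_K(V,Y).
\]

\begin{prop}\label{lifting}
The image of $\iota_V\circ\partial_V$ lies in the image of $\varepsilon_*:\Hom_K(V,Q)\to\Ext^d_K(V,Y)$.
\end{prop}

\begin{proof}
Put $E_\Theta=\bigotimes_{i\in\Theta}E_i$, on which $N_{\Theta,0}$ acts trivially. These form a cube of inclusions, whose total complex is a resolution of $L$. We construct $M_{\Theta,0}$-equivariant maps
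\[
\varphi_\Theta:\Ind_{U_0\cap M_\Theta}^{M_{\Theta,0}}E_\Theta\longrightarrow\tau_\Theta
\]
by induction on $|\Theta|$, starting from $\varphi_\emptyset$. For $\Theta'\subsetneq\Theta$, inducing $\varphi_{\Theta'}$ and composing with $\Ind_{P_{\Theta'}\cap M_\Theta}^{M_\Theta}\tau_{\Theta'}\to\tau_\Theta$ gives a map from $\Ind_{U_0\cap M_\Theta}^{M_{\Theta,0}}E_{\Theta'}$ to $\tau_\Theta$. By induction these maps are compatible. The colimit of the $E_{\Theta'}$ is their sum inside $E_\Theta$, as one sees by choosing linear complements of $k$ in each $E_i$. So we obtain a map on a subrepresentation of $\Ind_{U_0\cap M_\Theta}^{M_{\Theta,0}}E_\Theta$. Since $\tau_\Theta$ is injective, it extends to a map $\varphi_\Theta$.

By the Iwasawa decomposition, inducing to $K$ gives a map of cubes $\Ind_{U_0}^KE_\Theta\to A_\Theta$. In the derived category of $K$ we thus get a morphism $\Ind_{U_0}^KL\to C$. Its composite with $C\to Y[d]$ is obtained from the class of $L$ by inducing and applying $\varphi_\emptyset$. A map $\lambda:V\to L$ now yields a $K$-map $V\to\Ind_{U_0}^KL\to Q$, which $\varepsilon_*$ sends to $\pm\iota_V\partial_V(\lambda)$.
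\end{proof}

\section{Cup products on unipotent groups}

For $g\in G$ put $U_g=U\cap gIg^{-1}$. If $g\in N_G(T)$, then
\[
U_g=\prod_{\alpha\in\Phi^+}x_\alpha(\varpi^{\nu_\alpha(g)}\Oo)
\]
for certain integers $\nu_\alpha(g)$, which lie in $\{0,1\}$ when $g\in K$. A continuous homomorphism $c_i:\varpi^{\nu_{\alpha_i}(g)}\Oo\to k$ defines a class in $H^1(U_g,k)$ through the $\alpha_i$-coordinate. Let $Z_g\subseteq H^d(U_g,k)$ be the span of the products $c_1\cup\dots\cup c_d$ for which
\begin{equation}\label{transfer}
c_i\big(q\,\varpi^{\nu_{\alpha_i}(g)-1}\Oo\big)=0\qquad(1\leq i\leq d).
\end{equation}
This condition says that the transfer of $c_i$ to $\varpi^{\nu_{\alpha_i}(g)-1}\Oo$ is zero.

Suppose $g\in K$. As $E_i$ is injective over $U_g\cap U_{\alpha_i}$, each $c_i$ is the boundary of a $U_g$-invariant vector of $E_i/k$. Hence
\begin{equation}\label{Zimage}
Z_g\ \text{lies in the image of the connecting map}\ L^{U_g}\to H^d(U_g,k).
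\end{equation}

\begin{prop}\label{cup}
Assume \eqref{star}.
\begin{enumerate}
\item For every weight $V$, the map $\partial_V$ is non-zero.
\item For every $g\in N_G(T)\cap K$, we have $Z_g\neq0$.
\end{enumerate}
\end{prop}

\subsection{Large ramification}
Suppose $e\geq2h$. Choose an additive map $c:\Oo\to\Fp$ which kills $\varpi^{e-1}\Oo$ but not $\varpi^{e-2}\Oo$. Let $c_i$ be $c$ applied to the $\alpha_i$-coordinate. Its restriction to each $U_g$ with $g\in N_G(T)\cap K$ satisfies \eqref{transfer}. Put $b_\alpha=e-2\hgt(\alpha)\geq2$ and
\[
U'=\prod_{\alpha\in\Phi^+}x_\alpha(\varpi^{b_\alpha}\Oo).
\]
Whenever $i\alpha+j\beta$ is a root with $i,j\geq1$, we have $ib_\alpha+jb_\beta\geq b_{i\alpha+j\beta}+e$. By the commutator relations $U'$ is a group, and its coordinates define a homomorphism $U'\to\bigoplus_\alpha\varpi^{b_\alpha}\Oo/p\varpi^{b_\alpha}\Oo$.

Choose a $\Z_p$-basis of each $\varpi^{b_\alpha}\Oo$, and order all these elements by height. This gives a central series of $U'$ with quotients $\Z_p$, and dual classes $\chi_1,\dots,\chi_D\in H^1(U',\Fp)$. We can choose the bases so that each $c_i|_{U'}$ is one of the $\chi_l$. The product $\chi_1\cup\dots\cup\chi_D$ generates $H^D(U',\Fp)$. This follows by induction on $D$ from the isomorphism $H^D(U')\cong H^{D-1}(U'/\Z_p)\otimes H^1(\Z_p)$ for the last, central, basis element. Hence $c_1\cup\dots\cup c_d$ is non-zero on $U'$.

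Since $U'\subseteq U_g$, this proves (2). For (1), choose a non-zero $U_0$-invariant functional $V\to k$. By \eqref{Zimage} for $g=1$, the pullback of $c_1\cup\dots\cup c_d$ to $V$ is in the image of $\partial_V$. It is non-zero after restriction to $U'$, which acts trivially on $V$. \qed

\subsection{Large residue degree}
Suppose $f\geq d(3\log_2h+4)$. We treat both parts together. Let $(U_*,V)$ be $(U_0,V)$ in part (1) and $(U_g,k)$ in part (2). Write $U_*=\prod x_\alpha(\varpi^{\nu_\alpha}\Oo)$ and $R=k[[U_*]]$. The group $\mathbb T=(\Fq^\times)^d$ of $\Fq$-points of the adjoint torus acts on $U_*$ by conjugation. It has order prime to $p$, and its character group is $\Z\Phi/(q-1)\Z\Phi$.

\emph{Step 1: passing to Lie algebras.} Give $x_\alpha(p^m\varpi^{\nu_\alpha}a)$, for $a\in\Oo\setminus p\Oo$, the degree $2\hgt(\alpha)+m$. Give an ordered product of root elements the least degree of its factors. By the commutator relations and the Hall--Petrescu formula this is a $p$-valuation on $U_*$. Lazard's theorem (\cite[III.2.3.3]{Laz65}, \cite[Theorem 28.3]{Sch11}) identifies $\gr R$ with the enveloping algebra of
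\[
\g=\Big(\bigoplus_{\alpha\in\Phi^+}\varpi^{\nu_\alpha}\Oo X_\alpha\Big)\otimes_{\Z_p}k=\bigoplus_{j\in\Z/f}\g_j .
\]
The last decomposition is by the embeddings $a\mapsto a^{p^j}$ of $\Fq$ in $k$. The $\g_j$ commute with each other. The $\alpha$-part of $\g_j$ has degree $2\hgt(\alpha)$ and $\mathbb T$-weight $p^j\alpha$.

By Steinberg's theorem $V=\bigotimes_jV_j$, where $V_j$ is a simple algebraic representation with $p$-restricted highest weight, and $x_\alpha(a)$ acts on $V_j$ as $x_\alpha(\bar a^{p^j})$. In part (2) all $V_j$ are trivial. Let $v_j\in V_j$ be a lowest weight vector. It generates $V_j$ over the Lie algebra of $U$ \cite[II.3.15]{Jan03}. For a sum $\mu$ of simple roots, let $V_j(\mu)$ be the weight space whose weight exceeds that of $v_j$ by $\mu$. Give it degree $2\hgt(\mu)$ and $\mathbb T$-weight $p^j\mu$. Then $V$ is a filtered $R$-module with a compatible action of $\mathbb T$. Moreover $\gr V=\bigotimes_jV_j$ with $\g_j$ acting on the $j$-th factor, and $H_0(\g_j,V_j)=k$ has weight $0$.

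\emph{Step 2: the class.} Put $l=2+\lceil3\log_2h\rceil$ and $j_i=i(l+1)\in\Z/f$. As $f\geq d(l+1)$, the $d$ intervals $\{j_i-l+1,\dots,j_i+1\}$ are disjoint. Let $r_i\leq p-1$ be the largest integer with $X_{\alpha_i}^{r_i}v_{j_i}\neq0$. Projecting onto $\bigoplus_mV_{j_i}(m\alpha_i)$ gives a quotient $W_i=k[y_i]/(y_i^{r_i+1})$ of $V_{j_i}$, with $y_i$ acting as $X_{\alpha_i}$.

Let $R_i=k[[U_*\cap U_{\alpha_i}]]$ and $r=\max(r_i,1)$. The formula
\[
x_{\alpha_i}(\varpi^{\nu_{\alpha_i}}a)\longmapsto\sum_{m=0}^r\frac{(\bar a^{p^{j_i}}y_i)^m}{m!}
\]
defines a $\mathbb T$-equivariant map $R_i\to k[y_i]/(y_i^{r+1})$, through which $R_i$ acts on $W_i$. Since $R_i$ is a power series ring in $\mathbb T$-eigenvectors, this lifts equivariantly to $R_i\to k[[y_i]]$. We obtain extensions of filtered $R$-modules
\begin{equation}\label{extension}
0\longrightarrow k\,y_i^{r_i+1}\longrightarrow k[y_i]/(y_i^{r_i+2})\longrightarrow W_i\longrightarrow0,
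\end{equation}
with $y_i$ in degree $2$. Let $V\to\bigotimes_iW_i$ be the product of the maps $V_{j_i}\to W_i$ and of the maps $V_j\to V_j(0)=k$ for all other $j$. Let $\kappa\in\Ext^d_{U_*}(V,k)$ be the pullback of the product of the extensions \eqref{extension}.

In part (1) the middle term of \eqref{extension} has socle $k$, so it embeds in $E_i$. Hence $\kappa$ is in the image of $\partial_V$. In part (2) all $r_i$ are zero and $\kappa\in Z_g$, because \eqref{transfer} is automatic when $f\geq2$. It remains to show that $\kappa\neq0$.

The associated graded class in $\Ext^d_\g(\gr V,k)$ is an external product over $j$. For $j=j_i$ the factor is the pullback of the graded extension \eqref{extension} to $V_{j_i}$. It does not split, since $X_{\alpha_i}^{r_i+1}$ kills $v_{j_i}$, whereas $y_i^{r_i+1}$ kills no lift of $1\in W_i$. The other factors are non-zero functionals. So the graded class is non-zero by the K\"unneth formula. The kernel of our $d$-fold extension has $\mathbb T$-weight
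\[
\mu=\sum_{i=1}^d(r_i+1)p^{j_i}\alpha_i .
\]

\emph{Step 3: $\mu$ is not a weight of $H_{d-1}(\g,\gr V)$.} By the K\"unneth formula, each weight of this space is $\sum_jp^j\mu_j$ with at most $d-1$ of the $\mu_j$ non-zero. Each $\mu_j$ is a sum of at most $d-1$ positive roots and of some $\mu'$ with $V_j(\mu')\neq0$. We have $\mu'\leq(p-1)\sum_{\alpha>0}\alpha$ in the dominance order. There are $dh/2$ positive roots, each of height less than $h$. So the coefficients of $\mu_j$ in the simple roots lie between $0$ and $(p-1)h^3$.

One of our $d$ intervals, say the $i$-th, contains no $j$ with $\mu_j\neq0$. Suppose the weight equals $\mu$. Comparing coefficients of $\alpha_i$ and dividing by $p^{j_i}$ gives
\[
\sum_{j=2}^{f-l}m_jp^j\equiv r_i+1\pmod{q-1},\qquad 0\leq m_j\leq(p-1)h^3 .
\]
The left side is less than $h^3p^{f-l+1}\leq p^{f-1}<q-1$, and $1\leq r_i+1\leq p<q-1$. So the two sides are equal. This is impossible, as $p^2$ divides the left side.

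\emph{Step 4: conclusion.} Lift the minimal graded free resolution of $\gr V$ to a $\mathbb T$-equivariant filtered free resolution $P_\bullet\to V$ over $R$. Then $k\otimes_RP_m\cong H_m(\g,\gr V)$ as $\mathbb T$-modules. The product of the extensions \eqref{extension} is strictly exact. So $\kappa$ is represented by a filtered equivariant cocycle $P_d\to k(\mu)$, where $k(\mu)$ is the line of weight $\mu$. Its associated graded represents the graded class, so this cocycle is not zero. If it were a coboundary, then by averaging it would come from an equivariant map $P_{d-1}\to k(\mu)$. By Step 3 there is no such non-zero map. Hence $\kappa\neq0$. \qed

\section{Weights and simple Hecke modules in irreducible representations}

We assume \eqref{star} throughout.

\subsection{Weights}

\begin{thm}\label{weights}
Let $G$ be almost simple and simply connected. Every weight $V$ embeds in an irreducible admissible supersingular subquotient of $\Pi$.
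\end{thm}

\begin{proof}
By Propositions \ref{lifting} and \ref{cup}(1), and the injectivity of $\iota_V$, there is an embedding $V\hookrightarrow Q$. Let $X$ be the subrepresentation generated by $V$, and let $\pi$ be an irreducible quotient of $X$. Then $\pi$ is admissible and $V$ embeds in it. The image of $X^I$ in $\pi^I$ contains $V^I\neq0$, and it is supersingular by Theorem \ref{resolution}. So $\pi$ is supersingular by Theorem \ref{OV}.
\end{proof}

\subsection{Supersingular characters}
The class $\varepsilon$ induces an $\He$-linear map $Q^I\to H^d(I,Y)$. We compute the Hecke action on a part of its image.

Let $x\in H^d(I,Y)$ and $g\in G$. Restricting to $g^{-1}U_gg\subseteq I$ and evaluating functions at $g$ gives a class
\[
x(g)\in H^d(U_g,k)\otimes\tau .
\]
It depends only on $gI$. For $b\in B$, the class $x(bg)$ is obtained from $x(g)$ by transport of structure along $b$. The double coset formula gives, for $w\in N_G(T)$,
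\begin{equation}\label{hecke}
(xT_w)(g)=\sum_{g'\in U_g\backslash gIw^{-1}I/I}\cores_{U_g\cap U_{g'}}^{U_g}\res^{U_{g'}}_{U_g\cap U_{g'}}x(g').
\end{equation}
So the classes with $x(g)=0$ for all $g$ form a submodule. Let $\mathcal P$ be the quotient, whose elements we regard as functions of $g$.

Recall that $G$ is the disjoint union of the $BwI$ for $w\in W_0$. Let $\xi$ be a character of $T(\Fq)$. We say that $x\in\mathcal P$ has \emph{type} $(w,\xi)$ if the following hold:
\begin{itemize}
\item $x$ is supported on $BwI$;
\item $xT_u=\xi(u)x$ for all $u\in T(\Fq)$;
\item $x(g)\in Z_g\otimes\tau$ for all $g\in N_G(T)$.
\end{itemize}
For $g\in N_G(T)$ with image $w\in W_0$, put $J(g)=J(w)=\{s\in S\mid w\alpha_s\notin\Phi^+\}$. The groups $U_g$ and $U_{g\hat s}$ differ only in the component of the positive root $\pm w\alpha_s$. One has index $q$ in the other, and $U_g$ is the smaller one exactly when $s\in J(g)$.

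\begin{lem}\label{action}
Let $x$ have type $(w,\xi)$ and let $s\in S$.
\begin{enumerate}
\item If $s\in J(w)$, then $xT_{\hat s}=-x$ when $s\in S_\xi$, and $xT_{\hat s}=0$ otherwise.
\item If $s\notin J(w)$, then $xT_{\hat s}$ has type $(ws,s\xi)$. For $g\in N_G(T)$ above $w$, its value at $g\hat s$ is the restriction of $x(g)$ to $U_{g\hat s}$.
\end{enumerate}
\end{lem}

\begin{proof}
We evaluate \eqref{hecke} for $T_{\hat s}$ at an arbitrary $g\in N_G(T)$. There are $q$ cosets in $gI\hat s^{-1}I/I$.

Suppose $s\notin J(g)$. Then $U_g$ permutes these cosets transitively, so $(xT_{\hat s})(g)=\cores x(g\hat s^{-1})$. We claim that corestriction kills $Z_{g\hat s^{-1}}$. If the root by which the two groups differ is not simple, then every $c_i$ extends to $U_g$, and we get a multiple of $q$. If it is $\alpha_i$, then the $c_j$ with $j\neq i$ extend, and $\cores c_i=0$ by \eqref{transfer}. The projection formula proves the claim. So $(xT_{\hat s})(g)=0$.

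Suppose $s\in J(g)$. Then $U_g$ fixes all $q$ cosets. One of them is $g\hat s^{-1}I$. By the Bruhat decomposition in $\mathrm{SL}_2$, the others are $u_c\,g\,\alpha_s^\vee(c)I$ for $c\in\Fq^\times$, with $u_c\in U_{g\hat s}$. The elements $u_c$ normalise $U_g$ and act trivially on $Z_g\otimes\tau$. Therefore
\[
(xT_{\hat s})(g)=\res x(g\hat s^{-1})+\sum_{c\in\Fq^\times}x(g\alpha_s^\vee(c)).
\]
The last sum is $-x(g)$ if $s\in S_\xi$, and $0$ otherwise.

Both statements follow, since exactly one of $J(w)$ and $J(ws)$ contains $s$, and since restriction preserves \eqref{transfer}.
\end{proof}

\begin{lem}\label{factor}
If $x\neq0$ has type $(w,\xi)$, then the character $(J(w)\cap S_\xi,\xi)$ is a composition factor of $x\He$.
\end{lem}

\begin{proof}
Call the operation in Lemma \ref{action}(2) a \emph{descent}. Let $N^m$ be the span of the elements obtained from $x$ by at least $m$ successive descents. By Lemma \ref{action} these form a decreasing chain of submodules, with $N^0=x\He$.

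Fix $g\in N_G(T)$ above $w$. An $m$-fold descent of $x$ is determined by the restriction of $x(g)$ to a subgroup $U_{g'}\subseteq U_g$ of index $q^m$. Each $\nu_\alpha(g')$ is within a bounded distance of a fixed non-negative linear combination of the $\nu_{\alpha_i}(g')$. So for $m$ large, $\nu_{\alpha_i}(g')\geq\nu_{\alpha_i}(g)+e$ for some $i$. Then every $c_i$ restricts to zero on $U_{g'}$. Hence $N^m=0$ for $m$ large.

Choose $m$ with $x\in N^m\setminus N^{m+1}$. Separating supports and characters of $T(\Fq)$, we can write $x$ as a linear combination of elements of type $(w,\xi)$, each obtained by at least $m$ descents. By Lemma \ref{action}, the image of $x$ in $N^m/N^{m+1}$ is an eigenvector with the stated character.
\end{proof}

\begin{thm}\label{characters}
Let $G$ be almost simple and simply connected. Every supersingular character $\chi=(J,\xi)$ of $\He$ is a composition factor of $\pi^I$ for some irreducible admissible supersingular subquotient $\pi$ of $\Pi$.
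\end{thm}

\begin{proof}
There is a non-empty proper subset $J'\subseteq S$ with $J'\cap S_\xi=J$. Indeed, take $J'=J$ if $J\neq\emptyset$, and otherwise take $J'=\{s\}$ with $s\notin S_\xi$. The roots $\alpha_s$ satisfy a single linear relation, whose coefficients are positive. So there is a regular vector on which $\alpha_s$ is negative exactly for $s\in J'$. If $w\in W_0$ makes this vector dominant, then $J(w)=J'$.

Apply Proposition \ref{lifting} to $V=\Ind_I^K\one$, for which $\Hom_K(V,Q)=Q^I$. By Mackey's formula
\[
\Ext^d_{U_0}(V,k)=\bigoplus_{g\in(N_G(T)\cap K)/T_1}H^d(U_g,k).
\]
By \eqref{Zimage} the image of $\partial_V$ contains the sum of the $Z_g$ over all $g$ above $w$. This sum is non-zero by Proposition \ref{cup}(2), and $T(\Fq)$ permutes its summands simply transitively. So it contains a non-zero $\xi$-eigenvector.

Let $x\in\mathcal P$ be the image of this vector under $\iota_V$. Conjugation by $T$ permutes the spaces $Z_g$, so $x$ has type $(w,\xi)$. It is non-zero since $\varphi_\emptyset$ is injective. By Proposition \ref{lifting}, $x$ lies in the image of $Q^I$. So $\chi$ is a composition factor of $Q^I$ by Lemma \ref{factor}. We conclude by Lemma \ref{devissage}(2) and Theorem \ref{OV}.
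\end{proof}

\subsection{General split groups}
Now let $G$ be arbitrary, with centre $Z$. Let $\widetilde G=\prod G_i$ be the simply connected cover of its derived group, with the $G_i$ almost simple. We write $\widetilde K$, $\widetilde I$ and $\widetilde\He$ for the corresponding objects for $\widetilde G$. Let $G'\subseteq G$ be the image of $\widetilde G$. Then $G/G'$ is abelian, and $ZG'$ is open and normal of finite index. Taking tensor products, Theorems \ref{weights} and \ref{characters} give irreducible admissible supersingular representations of $\widetilde G$ with any prescribed weight, or with any prescribed supersingular character of $\widetilde\He$ as a composition factor of the invariants.

\begin{lem}\label{extend}
Let $\tilde\pi$ be an irreducible admissible representation of $\widetilde G$ which factors through $G'$. Suppose that a supersingular character $\tilde\chi$ of $\widetilde\He$ is a composition factor of $\tilde\pi^{\widetilde I}$. Then $\tilde\pi$ is contained in an irreducible admissible supersingular representation $\pi$ of $G$. Moreover some composition factor of $\pi^I$ contains a character of $\Hea$ restricting to $\tilde\chi$.
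\end{lem}

\begin{proof}
Extend the character by which the finite group $Z\cap G'$ acts to a smooth character of $Z$. This extends $\tilde\pi$ to $ZG'$. Let $\pi$ be an irreducible subrepresentation of its induction to $G$. By Clifford theory $\pi$ is admissible, and its restriction to $\widetilde G$ is a finite sum of conjugates of $\tilde\pi$, including $\tilde\pi$ itself.

The pro-$p$ group $T_1$ acts on the finite dimensional space $\pi^{\widetilde I}$, commutes with $\widetilde\He$, and has invariants $\pi^I$. Using the socle filtration for $T_1$, we see that $\pi^I$ and $\pi^{\widetilde I}$ have the same composition factors over $\widetilde\He$. So $\tilde\chi$ occurs in a composition factor $\m'$ of the $\He$-module $\pi^I$.

The algebra $\He$ is generated by the image of $\widetilde\He$ and by $\widetilde\Omega$, which normalises this image. So the finite dimensional simple module $\m'$ is semisimple over $\widetilde\He$. Conjugation by $T(\Fq)$ fixes $\tilde\chi$. Hence the $\tilde\chi$-isotypic part of $\m'$ contains an eigenvector of $T(\Fq)$, and thus a character of $\Hea$ restricting to $\tilde\chi$. This character is supersingular, so $\m'$ and $\pi$ are supersingular.
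\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The restriction of $V$ to $\widetilde K$ is irreducible. So it embeds in an irreducible admissible supersingular representation $\tilde\pi$ of $\widetilde G$. The kernel of $\widetilde G\to G$ is central and acts trivially on $V$, hence also on $\tilde\pi$. Let $\pi$ be given by Lemma \ref{extend}.

The abelian group $K/(K\cap G')$ acts smoothly on $\Hom_{\widetilde K}(V,\pi)\neq0$, so it has an eigenvector. Its character extends to $G/G'$. After twisting $\pi$ we therefore have $V\subseteq\pi$. The Hecke eigenvalues on $\Hom_K(V,\pi)$ are supersingular \cite{AHHV}, so $\pi$ is a quotient of $\pi(V,\psi')$ for some supersingular $\psi'$.

A supersingular character is determined by its values on the Hecke operators given by the cocharacters of $Z$, and these cocharacters embed in $\Omega$. So twisting $\pi$ by a suitable character of $\Omega$ changes $\psi'$ into $\psi$.
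\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
First let $\m=(\chi\otimes\rho)\otimes_{\He_\chi}\He$ be supersingular, and let $\tilde\chi$ be the restriction of $\chi$ to $\widetilde\He$. Choose an irreducible admissible $\tilde\pi$ such that $\tilde\chi$ occurs in $\tilde\pi^{\widetilde I}$. The kernel of $\widetilde G\to G$ acts on $\tilde\pi$ as it does on $\tilde\chi$, hence trivially. Lemma \ref{extend} gives a supersingular $\pi$, and a composition factor $\m'$ of $\pi^I$ containing a character $\chi'$ which restricts to $\tilde\chi$.

The characters $\chi$ and $\chi'$ differ by a character of $T(\Fq)$, and this extends to a character of $G/G'$ trivial on $I$. After twisting $\pi$ we may therefore assume that $\m'=(\chi\otimes\rho')\otimes_{\He_\chi}\He$. The group $\widetilde\Omega_\chi$ acts on $\Hom_k(\rho',\rho)$ through its abelian image in $\Omega$, so it has an eigenvector. Thus $\rho$ is a twist of $\rho'$ by a character, which extends to $\Omega$. Twisting $\pi$ once more, we get $\m'\cong\m$.

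Finally, let $\m=I_\He(P,\mathfrak n,P')$ be arbitrary, with $P=MN$. Condition \eqref{star} also holds for $M$. So $\mathfrak n$ is a composition factor of $\sigma^{I\cap M}$ for some irreducible admissible representation $\sigma$ of $M$. Parabolic induction of Hecke modules is exact. By Theorem \ref{OV}(2), $\m$ is therefore a composition factor of $(\Ind_P^G\sigma)^I$. Lemma \ref{devissage}(2) completes the proof.
\end{proof}

\end{document}
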